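\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[lmargin=1in, rmargin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bT}{\overline{\Theta}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Hypercomplex structures on K\"ahler and Moishezon manifolds]{Hypercomplex structures on compact K\"ahler and Moishezon manifolds are hyperK\"ahler}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a compact hypercomplex manifold is hyperK\"ahler as soon as one of its complex structures is K\"ahler or Moishezon. In particular there are no exotic hypercomplex structures, as conjectured by Verbitsky \cite{V05}. The proof takes traces against a closed $(2n-2,0)$-form, resembling those of Fu, Xu and Zhang \cite{FXZ}, and compares holomorphic symplectic forms with weak limits of Ricci-flat metrics.
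\end{abstract}
\maketitle

\section{Introduction}

Three integrable complex structures $I,J,K$ on a connected manifold $M$ of real dimension $4n$ form a hypercomplex structure when
\[
IJ=-JI=K .
\]
A Riemannian metric $g$ for which $I,J,K$ are isometries is said to be hyperhermitian. It is encoded by the form $\Omega=g(J\cdot,\cdot)+i\,g(K\cdot,\cdot)$, which has type $(2,0)$ for $I$. The successively weaker conditions
\[
d\Omega=0,\qquad \p\Omega=0,\qquad \p\Omega^{n-1}=0
\]
define hyperK\"ahler, HKT and quaternionic balanced \cite{LW} metrics. We call the hypercomplex structure itself hyperK\"ahler if it admits a hyperK\"ahler metric.

Suppose that $M$ is compact and that $(M,I)$ has a K\"ahler metric, unrelated to $J$ and $K$. Verbitsky \cite{V05} proved that $(I,J,K)$ then admits an HKT metric, and deduced that $(M,I)$ is holomorphically symplectic. By Yau's theorem \cite{Y}, $I$ is therefore part of some hyperK\"ahler triple $(I,J',K')$. This does not show that the given triple is hyperK\"ahler. Verbitsky called $(I,J,K)$ \emph{exotic} if it is not, and conjectured that exotic structures do not exist. Two cases of the conjecture are known to us. For $n=1$ it follows from Boyer's classification \cite{Boy}. When $(M,I)$ is a complex torus it was proved by Pipitone Federico and Verbitsky \cite{PV}, using flat affine structures.

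The question bears on the quaternionic Monge-Amp\`ere equation
\begin{equation}\label{qma}
(\Omega+\p\p_Ju)^n=e^{f+b}\Omega^n,\qquad \Omega+\p\p_Ju>0
\end{equation}
of Alesker and Verbitsky \cite{AV}, where $\p_J=J^{-1}\bp J$. Dinew and Sroka \cite{DS} solved it on hyperK\"ahler manifolds, and Gentili and Vezzoni \cite{GV} on locally conformally hyperK\"ahler manifolds. Fu, Xu and Zhang \cite{FXZ} solved the corresponding form-type equation on hyperK\"ahler manifolds. They work with the $(2n-2,0)$-form $\Omega^{n-1}$, for which the balanced condition is linear. Following \cite{DS}, they write traces as wedge products with closed forms, so that the anticommuting operators $\p,\bp,\p_J,\bp_J$ pass through a trace without producing curvature terms.

In \cite{FXZ} the closed forms are supplied by a hyperK\"ahler metric. Here a similar trace appears, but the order is reversed. We construct a closed positive $(2n-2,0)$-form first, allowing it to be singular, and use the resulting trace to find the hyperK\"ahler metric. This gives the following theorem.

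\begin{theorem}\label{main}
Let $(M,I,J,K)$ be a compact hypercomplex manifold. If the complex manifold $(M,I)$ admits a K\"ahler metric, or if it is Moishezon, then $(I,J,K)$ admits a hyperK\"ahler metric.
\end{theorem}

The K\"ahler case is Verbitsky's conjecture. In the Moishezon case no HKT metric is given at the outset, and the theorem implies that $(M,I)$ is projective. Thus a non-K\"ahler Mukai flop of a projective hyperK\"ahler manifold carries no hypercomplex structure. The hypothesis cannot be weakened to triviality of the canonical bundle, even for HKT manifolds, as nilmanifolds show \cite{BDV}. We record two consequences.

\begin{corollary}\label{cor1}
Let $(X,I)$ be a K\"ahler irreducible holomorphic symplectic manifold with K\"ahler cone $\mathcal K$. The hypercomplex structures $(I,J,K)$ extending $I$ are in bijection with $(\mathcal K/\R_{>0})\times S^1$.
\end{corollary}

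\begin{corollary}\label{cor2}
Under the assumptions of Theorem \ref{main}, equation \eqref{qma} has a solution $(u,b)\in C^\infty(M,\R)\times\R$ for every HKT form $\Omega$ and every $f\in C^\infty(M,\R)$.
\end{corollary}

Theorem \ref{main} comes from the equality case of an inequality of Wirtinger type. The models for this argument are Lichnerowicz's theorem that holomorphic maps minimize energy \cite{L} and Verbitsky's theorem on trianalytic subvarieties \cite{V95}. Section \ref{pre} fixes notation and derives the corollaries. The inequality is proved in Section \ref{degree}. In Sections \ref{kahler} and \ref{moish} we construct the currents to which it is applied; Section \ref{moish} is needed only in the Moishezon case. In Section \ref{equality} we show that equality holds, and Section \ref{final} completes the proof.

\section{Preliminaries and notation}\label{pre}

Types and holomorphicity always refer to $I$. We let $J$ act on complex forms by $(J\alpha)(v_1,\dots,v_k)=\alpha(Jv_1,\dots,Jv_k)$. For a $(1,0)$-vector $v$ put $jv=J\bar v$. Then $j$ is antilinear on $T^{1,0}M$ and $j^2=-1$. Let $\nabla$ be the Obata connection \cite{O}, the torsion-free connection with $\nabla I=\nabla J=0$.

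Let $D$ be the degree-preserving derivation of the exterior algebra that vanishes on functions and on $(1,0)$-forms, and equals $J$ on $(0,1)$-forms. It has bidegree $(1,-1)$, and its conjugate $\bar D$ has bidegree $(-1,1)$. Since $D$ vanishes in top degree,
\begin{equation}\label{adj}
D\alpha\wedge\beta=-\alpha\wedge D\beta
\end{equation}
whenever the degrees of $\alpha$ and $\beta$ add up to $4n$. We use the commutation relations of \cite{DS,FXZ} in the following form.

\begin{lemma}\label{comm}
\begin{enumerate}
\item $D\p=\p D$, $\bar D\bp=\bp\bar D$, $\p_J=\bp D-D\bp$ and $\p\p_J=-\p_J\p$.
\item If $\eta$ is a holomorphic $p$-form, then $\p_J\eta=0$. If $J\bar\eta$ is also holomorphic, then $\nabla\eta=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $e_a$ be a local frame of $T^{1,0}M$ with dual frame $e^a$. As $\nabla$ is torsion-free and preserves $I$ and $J$,
\[
\p=\sum e^a\wedge\nabla_{e_a},\qquad \bp=\sum\bar e^a\wedge\nabla_{\bar e_a},\qquad \p_J=-\sum J\bar e^a\wedge\nabla_{\bar e_a}.
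\]
The derivation $D$ is parallel, $De^a=0$ and $D\bar e^a=J\bar e^a$. This gives the first three identities, and they imply the fourth. A $(p,0)$-form $\eta$ is holomorphic exactly when $\nabla^{0,1}\eta=0$, and $J\bar\eta$ is holomorphic exactly when $\nabla^{1,0}\eta=0$. This gives (2).
\end{proof}

\begin{definition}
A $(2,0)$-form $\eta$ is \emph{$J$-real} if $\eta(v,jv)\in\R$ for all $(1,0)$-vectors $v$. It is \emph{positive} if $\eta(v,jv)\geq0$ for all $v$, and \emph{strictly positive} if $\eta(v,jv)>0$ for all $v\neq0$.
\end{definition}

By polarization, $\eta$ is $J$-real if and only if $h_\eta(v,w)=\eta(v,jw)$ is a Hermitian form. This is equivalent to $J\bar\eta=\eta$, because $(J\bar\eta)(v,jv)=\overline{\eta(v,jv)}$. Strictly positive forms $\Omega$ correspond to hyperhermitian metrics through $2g(v,\bar w)=h_\Omega(v,w)$. If $\nabla\Omega=0$, then $d\Omega=0$ and $g$ is hyperK\"ahler.

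Let $\Omega$ be strictly positive. In an $h_\Omega$-orthonormal basis $e_1,je_1,\dots,e_n,je_n$, every $(2,0)$-form $\eta$ satisfies
\begin{equation}\label{trace}
n\,\eta\wedge\Omega^{n-1}=\sum_{a=1}^n\eta(e_a,je_a)\,\Omega^n .
\end{equation}
The sum is half the trace of $h_\eta$. For positive $\eta$ it is nonnegative, and it vanishes only if $\eta=0$. The $n$-th powers of any two strictly positive forms differ by a positive factor.

For a $(1,1)$-form $\alpha$ write $|v|^2_\alpha=-i\alpha(v,\bar v)$. Define
\[
P=\tfrac i2D:\Lambda^{1,1}\to\Lambda^{2,0},\qquad R=i\bar D:\Lambda^{2,0}\to\Lambda^{1,1}.
\]
From $D\alpha(v,w)=\alpha(Jv,w)+\alpha(v,Jw)$ and $\bar D\eta(v,\bar w)=\eta(v,jw)$ we get
\begin{equation}\label{PR}
P\alpha(v,jv)=\tfrac12\big(|v|_\alpha^2+|jv|_\alpha^2\big),\qquad R\eta(v,\bar w)=i\,\eta(v,jw),\qquad PR\eta=\eta .
\end{equation}
So $P$ sends real forms to $J$-real forms, and semipositive forms to positive forms. For a function $u$,
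\begin{equation}\label{Pu}
\p\p_Ju=2P(i\p\bp u),\qquad \p u\wedge\p_Ju=2P(i\p u\wedge\bp u).
\end{equation}

A compact complex manifold is a \emph{Fujiki manifold} if it has a K\"ahler modification. K\"ahler manifolds and Moishezon manifolds are Fujiki. Fujiki manifolds satisfy the $\p\bp$-lemma and have a Hodge decomposition \cite{DGMS}. In particular their holomorphic forms are closed, and every $\p$-closed $(p,0)$-form or current is the sum of a holomorphic form and a $\p$-exact one. We write $[\alpha]\in H^{1,1}$ for the class of a $\bp$-closed $(1,1)$-form or current.

\begin{lemma}\label{oneforms}
If $(M,I,J,K)$ is hypercomplex and $(M,I)$ is Fujiki, then every holomorphic $1$-form $\xi$ satisfies $\nabla\xi=0$.
\end{lemma}
\begin{proof}
We have $\p J\bar\xi=\p D\bar\xi=D\p\bar\xi=0$. Hence $J\bar\xi=\xi'+\p u$ with $\xi'$ holomorphic and $u$ a complex function. Now $\p_JJ\bar\xi=-J^{-1}\overline{\p\xi}=0$ and $\p_J\xi'=0$, so $\p\p_Ju=0$. By \eqref{trace}--\eqref{Pu}, the trace of $i\p\bp u$ with respect to a hyperhermitian metric vanishes. The maximum principle, applied to $\re u$ and $\im u$, shows that $u$ is constant. Thus $J\bar\xi$ is holomorphic, and Lemma \ref{comm} applies.
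\end{proof}

The next notion makes sense on any complex manifold.

\begin{definition}\label{domdef}
A real $(1,1)$-current $T$ \emph{dominates} a smooth $(2,0)$-form $\sigma$ if
\begin{equation}\label{dom}
|v|_T^2+|w|_T^2\geq2\re\sigma(v,w)
\end{equation}
as distributions, for all local smooth $(1,0)$-vector fields $v,w$.
\end{definition}

\begin{remark}\label{domrem}
\upshape
Let $T_\ac$ denote the absolutely continuous part of a positive current. Then $T$ dominates $\sigma$ if and only if $T$ is positive and, at almost every point,
\begin{equation}\label{domac}
|v|_{T_\ac}^2+|w|_{T_\ac}^2\geq2|\sigma(v,w)|\quad\text{for all }v,w .
\end{equation}
Indeed, \eqref{dom} with $w=0$ gives positivity. Taking absolutely continuous parts in \eqref{dom} for a countable dense set of constant fields in a chart, and then rotating $w$ by a phase, gives \eqref{domac}. The converse holds because the singular part of $T$ is positive. So for a positive current, domination can be checked on a dense Zariski open set.
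\end{remark}

We call a simply connected Fujiki manifold \emph{irreducible holomorphic symplectic} (IHS) if its algebra of holomorphic forms is generated by a symplectic form. We call it \emph{irreducible Calabi-Yau} if its dimension is at least three and this algebra is generated by a nowhere vanishing form of top degree. The following is the Beauville-Bogomolov theorem \cite{Be} in the K\"ahler case. In the Moishezon case it is due to Biswas, Cao, Dumitrescu and Guenancia \cite{BCDG}.

\begin{theorem}\label{BB}
A compact K\"ahler or Moishezon manifold with vanishing real first Chern class has a finite \'etale cover $X_0\times X_1\times\dots\times X_r$, where $X_0$ is a complex torus (possibly a point) and each $X_k$ with $k\geq1$ is IHS or irreducible Calabi-Yau.
\end{theorem}

Let $X$ be a Fujiki manifold of dimension $2m$, and let $\sigma$ be a holomorphic $2$-form with $\sigma^m\not\equiv0$. For $\alpha,\beta\in H^{1,1}(X)$ put
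\begin{equation}\label{q}
q_\sigma(\alpha,\beta)=\frac m2\cdot\frac{\int_X\alpha\wedge\beta\wedge(\sigma\wedge\bar\sigma)^{m-1}}{\int_X(\sigma\wedge\bar\sigma)^m}.
\end{equation}
This form is complex bilinear, and real on real classes. On a K\"ahler IHS manifold it is a positive multiple of the Beauville-Bogomolov form. The following standard lemma explains the normalization.

\begin{lemma}\label{normal}
Let $(V,\omega)$ be a connected K\"ahler manifold of dimension $2m$, not necessarily compact. Suppose that its holomorphic $2$-forms are the constant multiples of a parallel symplectic form $\sigma$. Then there is a constant $c>0$ such that each point has a coframe with
\[
\omega=i\sum_{a=1}^{2m}e^a\wedge\bar e^a,\qquad \sigma=c\sum_{a=1}^me^{2a-1}\wedge e^{2a}.
\]
Consequently $c\,\omega$ dominates $\sigma$, and
\[
\tfrac m2\,\omega^2\wedge(\sigma\wedge\bar\sigma)^{m-1}=c^{-2}(\sigma\wedge\bar\sigma)^m.
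\]
\end{lemma}
\begin{proof}
In a suitable unitary coframe $\sigma=\sum c_ae^{2a-1}\wedge e^{2a}$, with constants $c_a>0$. The sum of the terms with a given value of $c_a$ is a parallel, hence holomorphic, $2$-form. So all the $c_a$ are equal. Domination follows from the Cauchy-Schwarz inequality. The forms $\omega^2\wedge(\sigma\wedge\bar\sigma)^{m-1}$ and $(\sigma\wedge\bar\sigma)^m$ are the same volume element multiplied by $2m((m-1)!)^2c^{2m-2}$ and by $(m!)^2c^{2m}$ respectively.
\end{proof}

We now explain how the corollaries follow from Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{cor1}]
Fix a symplectic form $\sigma$. Given $(I,J,K)$, the theorem provides a hyperK\"ahler form $\Omega$. It is holomorphic, so $\Omega=z\sigma$ for some $z\neq0$, and $z$ is unique up to a positive factor. The form $\omega=R\Omega$ is a Ricci-flat K\"ahler form. Assign to $(I,J,K)$ the ray of $[\omega]$ and the phase $z/|z|$.

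Conversely, given a ray and a phase, take a Ricci-flat form $\omega$ with class in the ray. By Bochner's theorem $\sigma$ is parallel. There is exactly one $z$ with the given phase for which $z\sigma$ has $c=1$ in Lemma \ref{normal}. The formula $\omega(v,\bar w)=iz\sigma(v,J\bar w)$ then defines a parallel complex structure $J$ anticommuting with $I$. By uniqueness in Yau's theorem, the two constructions are mutually inverse.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Since $M$ is hyperK\"ahler, $\Omega=\Omega_1+\p\xi$ with $\Omega_1$ holomorphic, hence parallel. The form $\p\xi$ is $\p_J$-closed, so it equals $\p\p_J\varphi$ by the $\p\p_J$-lemma \cite{GLV}. Taking $J$-real parts, we may assume that $\Omega_1$ is $J$-real and $\varphi$ is real. At a maximum point of $\varphi$ we have $\Omega_1\geq\Omega>0$, so $\Omega_1$ is a hyperK\"ahler form. Now \eqref{qma} is the equation for $u+\varphi$ with background $\Omega_1$, which is solvable by \cite{DS}.
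\end{proof}

\section{Degree Estimate}\label{degree}

Verbitsky \cite{V05} observed that $P\omega$ is an HKT form when $\omega$ is K\"ahler. On a Fujiki manifold this construction gives a singular form, but its $(n-1)$-st power is still a $\p$-closed current, and this is all we need. For a bivector $\pi$, we write $\pi(\eta)$ for its value on a $(2,0)$-form $\eta$. If both are holomorphic, $\pi(\eta)$ is a constant.

\begin{theorem}\label{deg}
Let $(M,I,J,K)$ be a compact hypercomplex manifold such that $(M,I)$ is Fujiki and has holomorphically trivial canonical bundle. Then there are a holomorphic volume form $\Theta$ with $\int_M\Theta\wedge\bT=1$, a holomorphic bivector field $\pi$, and a linear functional $\ell$ on $H^{1,1}(M)$, real on real classes, with the following properties.
\begin{enumerate}
\item $\ell([\alpha])=\int_M\pi(P\alpha)\,\Theta\wedge\bT$ for every closed $(1,1)$-form $\alpha$.
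\item $\ell([R\sigma])=\pi(\sigma)$ for every holomorphic $2$-form $\sigma$.
\item $\ell([T])>0$ for every closed positive $(1,1)$-current $T$ with $T_\ac\neq0$.
\item If a closed current $T$ dominates a holomorphic $2$-form $\sigma$, then
\[
\ell([T])\geq\re\pi(\sigma).
\]
If equality holds, then $\sigma$ is positive, and in particular $J$-real.
\end{enumerate}
\end{theorem}

In (2), the form $R\sigma$ is $\bp$-closed by Lemma \ref{comm}. We do not yet know that it is closed or real.

Choose a modification $\mu:\widetilde M\to M$ and a K\"ahler form $\omega$ on $\widetilde M$. Let $U\subset M$ be a dense Zariski open set over which $\mu$ is an isomorphism. If $M$ is K\"ahler, one may take $\widetilde M=U=M$. By \eqref{PR}, the form
\[
\Omega=P\omega
\]
is strictly positive on $U$.

\begin{lemma}\label{closed}
The form $\Omega^{n-1}$ has integrable coefficients and defines a $\p$-closed current on $M$.
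\end{lemma}
\begin{proof}
The positive form $\omega^{n-1}$ has finite mass on $U$, and its extension by zero is the closed current $\mu_*\omega^{n-1}$. Since $D$ is a derivation and $D^2\omega=0$,
\[
\Omega^{n-1}=\frac{(i/2)^{n-1}}{(n-1)!}\,D^{n-1}\big(\omega^{n-1}\big).
\]
The claim follows because $D$ is a smooth bundle map on $M$ that commutes with $\p$.
\end{proof}

Let $\Theta$ be a holomorphic volume form. For a smooth $(2,0)$-form $\eta$ on $M$, define
\[
\deg\eta=\int_U\eta\wedge\Omega^{n-1}\wedge\bT .
\]
This is a variant of the degree map in \cite{GLV}. By Lemma \ref{closed} and $d\bT=0$, it vanishes on $\p$-exact forms. For smooth HKT metrics the next lemma is due to Verbitsky \cite{V07}.

\begin{lemma}\label{phase}
After multiplication by a constant, $\Theta$ is parallel, is a positive multiple of $\Omega^n$ on $U$, and satisfies $\int_M\Theta\wedge\bT=1$.
\end{lemma}
\begin{proof}
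Fix a smooth strictly positive form $\Omega_0$ on $M$. Write $\Theta=e^{i\vartheta}\Theta_+$, where $\Theta_+$ is a positive multiple of $\Omega_0^n$ and $\vartheta:M\to\R/2\pi\mathbb Z$ is smooth. Then
\[
0=\deg\p\big(e^{i\vartheta}\p_J\vartheta\big)=\int_U\big(\p\p_J\vartheta+i\,\p\vartheta\wedge\p_J\vartheta\big)\wedge\Omega^{n-1}\wedge\bT_+ .
\]
By \eqref{Pu}, $\p\p_J\vartheta$ is $J$-real and $\p\vartheta\wedge\p_J\vartheta$ is positive. Taking imaginary parts and using \eqref{trace} and \eqref{PR}, we find $d\vartheta=0$. We may therefore assume that $\Theta=\Theta_+$, and rescale it to have unit volume. Then $J\bT=\Theta$, so $\Theta$ is parallel by Lemma \ref{comm}.
\end{proof}

\begin{lemma}\label{Psi}
There is a smooth closed semipositive $(2n-1,2n-1)$-form $\Psi$ on $\widetilde M$ such that, on $U$,
\begin{equation}\label{Psieq}
P\alpha\wedge\Omega^{n-1}\wedge\bT=\alpha\wedge\Psi\quad\text{for all $(1,1)$-forms }\alpha .
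\end{equation}
\end{lemma}
\begin{proof}
We have $D^n(\alpha\wedge\omega^{n-1})=n!\,D\alpha\wedge(D\omega)^{n-1}$. Applying \eqref{adj} $n$ times gives
\[
P\alpha\wedge\Omega^{n-1}\wedge\bT=\alpha\wedge\omega^{n-1}\wedge\Xi,\qquad \Xi=\frac{(-i/2)^n}{n!}D^n\bT .
\]
The $(n,n)$-form $\Xi$, which up to a constant is the calibration of Grantcharov and Verbitsky \cite{GrV}, is parallel on $M$ and hence closed. Put $\Psi=\omega^{n-1}\wedge\mu^*\Xi$. By \eqref{trace}, the left side of \eqref{Psieq} is nonnegative when $\alpha\geq0$. So $\Psi$ is semipositive on $U$, and by continuity on all of $\widetilde M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{deg}]
For a $\bp$-closed $(1,1)$-form $\alpha$ put
\[
\ell([\alpha])=\int_{\widetilde M}\mu^*\alpha\wedge\Psi=\deg P\alpha .
\]
Since $\Psi$ is closed and real, $\ell$ is well defined and real on real classes.

By Lemma \ref{closed}, $\Omega^{n-1}$ differs from a holomorphic $(2n-2)$-form $\psi$ by a $\p$-exact current. Define $\pi$ by $\eta\wedge\psi=\pi(\eta)\Theta$. Then
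\[
\deg\eta=\int_M\pi(\eta)\,\Theta\wedge\bT\qquad\text{whenever }\p\eta=0 .
\]
Taking $\eta=P\alpha$, which is $\p$-closed if $\alpha$ is closed, gives (1). Taking $\eta=\sigma=PR\sigma$ gives (2).

Let $T$ be closed and positive. Its pull-back $\mu^*T$, defined through local potentials, is a closed positive current in the class $\mu^*[T]$. Since $\Psi$ is smooth, closed and semipositive,
\begin{equation}\label{mass}
\ell([T])=\int_{\widetilde M}\mu^*T\wedge\Psi\geq\int_UT_\ac\wedge\Psi=\int_UPT_\ac\wedge\Omega^{n-1}\wedge\bT .
\end{equation}
Together with \eqref{trace} and \eqref{PR}, this proves (3).

Now suppose that $T$ dominates $\sigma$, and put $\eta=PT_\ac-\frac12(\sigma+J\bar\sigma)$. Taking $w=jv$ in \eqref{domac}, we obtain at almost every point
\begin{equation}\label{wirt}
\eta(v,jv)\geq|\sigma(v,jv)|-\re\sigma(v,jv)\geq0\quad\text{for all }v .
\end{equation}
By \eqref{trace}, $\deg J\bar\sigma=\overline{\deg\sigma}=\overline{\pi(\sigma)}$. So \eqref{mass} gives
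\[
\ell([T])-\re\pi(\sigma)\geq\int_U\eta\wedge\Omega^{n-1}\wedge\bT\geq0 .
\]
If equality holds, then $\eta=0$ almost everywhere, and \eqref{wirt} forces $\sigma(v,jv)$ to be real and nonnegative for all $v$. By continuity this holds at every point of $M$.
\end{proof}

\section{Bound on the Symplectic Form}\label{kahler}

No hypercomplex structure is involved in this section or the next. The class to which we will apply Theorem \ref{deg} is not known in advance to be K\"ahler. We therefore need dominating currents in every normalized class of the positive cone.

\begin{theorem}\label{curK}
Let $X$ be a K\"ahler IHS manifold with symplectic form $\sigma$. Then $q_\sigma$ is nondegenerate. If $\kappa\in H^{1,1}(X,\R)$ and $q_\sigma(\kappa,\kappa)=1$, then one of the classes $\pm\kappa$ contains a closed current dominating $\sigma$.
\end{theorem}

We take limits of K\"ahler forms on nearby fibres of a deformation, an idea of Huybrechts \cite{H}. The additional observation is that \eqref{dom} is linear, so it survives the limit.

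\begin{lemma}\label{limit}
Let $Y_t$ be a family of compact complex manifolds over a ball, trivialized as a family of smooth manifolds, with $Y_0$ K\"ahler. Let $\sigma_t$ be a smooth family of $(2,0)$-forms. Suppose that $t_i\to0$, that $T_i$ is a closed current on $Y_{t_i}$ dominating $\sigma_{t_i}$, and that the de Rham classes of the $T_i$ converge to $\kappa$. Then $\kappa$ contains a closed current on $Y_0$ dominating $\sigma_0$.
\end{lemma}
\begin{proof}
By the Kodaira-Spencer stability theorem, there is a smooth family of K\"ahler forms $\chi_t$ for small $t$. The currents $T_i$ are positive, and their masses $\int T_i\wedge\chi_{t_i}^{\dim Y_0-1}$ are cohomological, hence bounded. A subsequence converges weakly, as measures, to a closed current $T\in\kappa$. The complex structures converge smoothly, so $T$ has type $(1,1)$ on $Y_0$. Given $(1,0)$-fields $v,w$ on $Y_0$, apply \eqref{dom} for $T_i$ to their $(1,0)$-parts on $Y_{t_i}$. These converge smoothly to $v,w$, so \eqref{dom} holds for $T$.
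\end{proof}

\begin{proof}[Proof of Theorem \ref{curK}]
By \cite{Be}, $q_\sigma$ has signature $(1,b_2-3)$ on $H^{1,1}(X,\R)$. So the set of classes of positive square has two opposite components. The one containing the K\"ahler classes is the positive cone. Also by \cite{Be}, the Kuranishi family $X_t$ of $X$ has a smooth base, and its period map is a local isomorphism. Hence there are $t_i\to0$ such that $X_{t_i}$ has no nonzero rational $(1,1)$-class. On such a manifold the K\"ahler cone is the whole positive cone \cite{H,Bou}.

Extend $\sigma$ to a smooth family of holomorphic symplectic forms $\sigma_t$. Let $\kappa_i$ be the $(1,1)$-part of $\kappa$ on $X_{t_i}$, rescaled by a positive factor so that $q_{\sigma_{t_i}}(\kappa_i,\kappa_i)=1$. Then $\kappa_i\to\kappa$. After passing to a subsequence, and replacing $\kappa$ by $-\kappa$ if necessary, all the $\kappa_i$ are K\"ahler.

Let $\omega_i\in\kappa_i$ be the Ricci-flat K\"ahler form \cite{Y}. By Bochner's theorem $\sigma_{t_i}$ is parallel, so Lemma \ref{normal} applies. Its constant satisfies $c^{-2}=q_{\sigma_{t_i}}(\kappa_i,\kappa_i)=1$. Thus $\omega_i$ dominates $\sigma_{t_i}$, and Lemma \ref{limit} gives the required current.
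\end{proof}

\section{Bound in the Moishezon Case}\label{moish}

\begin{theorem}\label{curM}
The conclusions of Theorem \ref{curK} also hold for Moishezon IHS manifolds.
\end{theorem}

We repeat the argument on a singular minimal model. A \emph{primitive symplectic variety} is a normal compact K\"ahler variety $Z$ with rational singularities and $H^1(Z,\mathcal O_Z)=0$, such that the holomorphic $2$-forms on $Z_{\rm reg}$ are the multiples of a symplectic form $\sigma$. We use the following results about such varieties.

\begin{itemize}
\item[(a)] (Bakker and Lehn \cite{BL}.) The form $\sigma$ extends to every resolution, and $H^2(Z,\Q)$ is a Hodge substructure of the cohomology of the resolution. It carries a quadratic form $\mathbf q$ of signature $(3,b_2-3)$. The space $H^{1,1}(Z,\R)$ is the orthogonal complement of the positive plane $\Pi$ spanned by $\re\sigma$ and $\im\sigma$. On this space $\mathbf q$ is a positive multiple of $q_\sigma$, computed on a resolution, and the K\"ahler classes form an open convex subcone of the positive cone.

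Moreover, $Z$ has a locally trivial deformation $Z_t$ over a ball, with primitive symplectic fibres and constant $(H^2,\mathbf q)$, such that $t\mapsto\Pi_t$ is an open map to the space of positive planes. This deformation has a simultaneous resolution $Y_t\to Z_t$ by blow-ups.

\item[(b)] (Das, Hacon and P\u aun \cite{DHP}, extending \cite{DP}.) Let $\beta$ be a K\"ahler class on $Z$, and let $\alpha$ be a limit of K\"ahler classes. If $\int_V\alpha^k\beta^{d-k}>0$ for every irreducible subvariety $V$ of dimension $d>0$ and all $0\leq k\leq d$, then $\alpha$ is K\"ahler.

\item[(c)] Every K\"ahler class on $Z$ contains a closed positive current with bounded potentials which is a Ricci-flat K\"ahler form on $Z_{\rm reg}$ \cite{EGZ,Pa}. All holomorphic tensors on $Z_{\rm reg}$ are parallel for it \cite{CGGN}.
\end{itemize}

\begin{lemma}\label{sing}
Let $Z$ and $Y_0$ be as in \textup{(a)}. If $\kappa\in H^{1,1}(Z,\R)$ and $q_\sigma(\kappa,\kappa)=1$, then the pull-back to $Y_0$ of one of the classes $\pm\kappa$ contains a closed current dominating $\sigma$.
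\end{lemma}
\begin{proof}
We first show that the K\"ahler cone of $Z_t$ equals its positive cone for a dense set of $t$. Let $F$ be a rational polynomial on $H^2$, and consider the closed set of those $t$ for which $F$ is invariant under the rotations of $\Pi_t$. The infinitesimal rotations of an open set of planes span $\mathfrak{so}(\mathbf q)$. So this set has empty interior unless $F$ is a polynomial in $\mathbf q$. By Baire's theorem, for a dense set of $t$, every rational polynomial invariant under the rotations of $\Pi_t$ is a polynomial in $\mathbf q$.

Fix such a $t$ and an irreducible subvariety $V\subset Z_t$ of dimension $d>0$. The polynomial $\alpha\mapsto\int_V\alpha^d$ is rational, and it is invariant under the rotations of $\Pi_t$ for reasons of type. It is also positive on K\"ahler classes. So $d$ is even, and the polynomial is a positive multiple of $\mathbf q^{d/2}$. Any two classes of the positive cone pair positively under $\mathbf q$. By polarization, all mixed intersection numbers of such classes on $V$ are positive. By (b), the K\"ahler cone is closed in the positive cone. It is also open, so the two coincide.

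Now choose $t_i\to0$ in this dense set. As in the proof of Theorem \ref{curK}, we obtain a smooth family of holomorphic forms $\sigma_t$ on $Y_t$, and K\"ahler classes $\kappa_i\to\pm\kappa$ on $Z_{t_i}$ with $q_{\sigma_{t_i}}(\kappa_i,\kappa_i)=1$. Let $T_i$ be the pull-back to $Y_{t_i}$ of the current in $\kappa_i$ given by (c). Lemma \ref{normal} applies on the regular locus of $Z_{t_i}$. Since $T_i$ has bounded potentials, the Bedford-Taylor product $T_i^2$ represents $[T_i]^2$ and has no mass on proper analytic subsets. So again $c^{-2}=q_{\sigma_{t_i}}(\kappa_i,\kappa_i)=1$. By Remark \ref{domrem}, $T_i$ dominates $\sigma_{t_i}$ on $Y_{t_i}$, and Lemma \ref{limit} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curM}]
Let $\dim X=2m$. On a smooth projective modification of $X$, the divisor of $\sigma^m$ is exceptional, so the canonical class has numerical dimension zero. By \cite{Dr}, $X$ is therefore bimeromorphic to a $\Q$-factorial terminal projective variety $Z$ with numerically trivial canonical class. On $Z$ the divisor of $\sigma^m$ is effective and numerically trivial, hence zero.

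Let $W$ be a smooth projective variety with bimeromorphic morphisms $a:W\to X$ and $b:W\to Z$. Both $X$ and $Z$ are terminal, and $\sigma^m$ trivializes their canonical sheaves. So $a$ and $b$ have the same exceptional prime divisors $E_s$, namely the components of the zero divisor of $\sigma^m$ on $W$. Thus $X$ and $Z$ are isomorphic in codimension one, and $Z$ is a primitive symplectic variety. We may assume that $b$ factors through the resolution $Y_0$ of (a).

Let $N$ be the span of the classes $[E_s]$. Then
\begin{equation}\label{split}
H^{1,1}(W,\R)=a^*H^{1,1}(X,\R)\oplus N=b^*H^{1,1}(Z,\R)\oplus N .
\end{equation}
The first equality holds because $X$ is smooth. For the second, recall that $Z$ has rational singularities, so $b^*H^2(Z,\R)$ consists of the classes that vanish on all curves contracted by $b$ \cite[\S12.1]{KM}. Since $Z$ is $\Q$-factorial, every class on $W$ agrees on these curves with a unique element of $N$.

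Both decompositions in \eqref{split} are $q_\sigma$-orthogonal. Indeed, by the functoriality of reflexive forms on klt varieties \cite{Ke}, the restriction of $\sigma$ to a dense open subset of $E_s$ is pulled back from $b(E_s)$. As $\dim b(E_s)<\dim E_s$, we get
\[
\int_{E_s}b^*\beta\wedge(\sigma\wedge\bar\sigma)^{m-1}=0
\]
for every K\"ahler form $\beta$ on $Z$, and the classes of such forms span $H^{1,1}(Z,\R)$. The same dimension count applies to $a$, with any smooth closed $(1,1)$-form on $X$.

It follows that $a_*b^*:H^{1,1}(Z,\R)\to H^{1,1}(X,\R)$ is an isomorphism preserving $q_\sigma$. By (a), $q_\sigma$ is nondegenerate on $X$. Given $\kappa=a_*b^*\kappa'$ with $q_\sigma(\kappa,\kappa)=1$, apply Lemma \ref{sing} to $\kappa'$. Pull the resulting current back to $W$ and push it forward to $X$. This gives a closed positive current in $\pm\kappa$, which dominates $\sigma$ by Remark \ref{domrem}.
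\end{proof}

\section{The Case of Equality}\label{equality}

\begin{theorem}\label{eq}
Let $(M,I,J,K)$ be a compact hypercomplex manifold such that $(M,I)$ is K\"ahler or Moishezon, and is a product $X_0\times\dots\times X_r$ as in Theorem \ref{BB}. Then each $X_k$ with $k\geq1$ is IHS, and has a symplectic form $\sigma_k$ whose pull-back to $M$ is positive.
\end{theorem}

We do not assume that $J$ respects the product decomposition.

\begin{proof}
Let $\Theta,\pi,\ell$ be given by Theorem \ref{deg}. Fix $k\geq1$ and write $M=X\times M'$ with $X=X_k$. We identify forms, currents and classes on the factors with their pull-backs.

For $s\geq1$, contraction with a volume form identifies the holomorphic vector fields on $X_s$ with the holomorphic forms of degree $\dim X_s-1$. So there are none except zero. By the K\"unneth formula, $\pi=\pi_0+\dots+\pi_r$, where $\pi_s$ is a holomorphic bivector field on $X_s$.

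Let $\alpha$ be a closed $(1,1)$-form on $X$. Then $P\alpha$ is locally a sum of terms $\xi\wedge\xi'$ in which $\xi$ is a $(1,0)$-form on $X$. Hence $\pi_s(P\alpha)=0$ for $s\neq k$, and Theorem \ref{deg}(1) gives
\begin{equation}\label{lk}
\ell([\alpha])=\int_M\pi_k(P\alpha)\,\Theta\wedge\bT .
\end{equation}
Apply Theorem \ref{deg}(3) to the push-forward of a K\"ahler form from a modification of $X$. It shows that $\ell$ does not vanish identically on $H^{1,1}(X)$, so $\pi_k\neq0$. Thus $X$ has a nonzero holomorphic form of degree $\dim X-2$, and it must be IHS.

Let $\dim X=2m$. The holomorphic bivector fields on $X$ form a line. So there is a symplectic form $\sigma$ on $X$ such that $\pi_k(\eta)\,\sigma^m=m\,\eta\wedge\sigma^{m-1}$ for all $(2,0)$-forms $\eta$ on $X$. Write $\Theta=\sigma^m\wedge\Theta'$, where $\Theta'$ is a holomorphic volume form on $M'$. For all $(2,0)$-forms $\eta$ on $M$ we then have
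\begin{equation}\label{pik}
\pi_k(\eta)\,\Theta=m\,\eta\wedge\sigma^{m-1}\wedge\Theta',\qquad\text{and in particular}\qquad \pi(\sigma)=m .
\end{equation}

Consider the $\bp$-closed $(1,1)$-form
\[
\rho=R\sigma,\qquad \bar\rho=-iD\bar\sigma .
\]
By \eqref{PR}, $\rho(v,\bar w)=0$ when $v$ is tangent to $M'$. So $\rho$ is a $(0,1)$-form with values in the pull-back of the holomorphic cotangent bundle of $X$. Since $X$ has no holomorphic $1$-forms, the K\"unneth formula shows that the class $\kappa=[\rho]$ lies in $H^{1,1}(X)\subset H^{1,1}(M)$.

We claim that
\begin{equation}\label{dual}
\ell(\alpha)=m\,q_\sigma(\alpha,\kappa)\qquad\text{for all }\alpha\in H^{1,1}(X).
\end{equation}
It suffices to treat a real closed form $\alpha$ on $X$. Note that $\alpha\wedge\bar\sigma^m=0$, and that $D$ annihilates $\sigma$ and $\Theta'$. By \eqref{lk}, \eqref{pik} and \eqref{adj},
\begin{align*}
\ell([\alpha])&=\frac{im}2\int_MD\alpha\wedge\sigma^{m-1}\wedge\Theta'\wedge\bar\sigma^m\wedge\overline{\Theta'}\\
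&=-\frac{im}2\int_M\alpha\wedge\sigma^{m-1}\wedge\Theta'\wedge D\big(\bar\sigma^m\wedge\overline{\Theta'}\big)\\
&=\frac{m^2}2\int_M\alpha\wedge\bar\rho\wedge(\sigma\wedge\bar\sigma)^{m-1}\wedge\Theta'\wedge\overline{\Theta'} .
\end{align*}
The left side is real, so we may replace $\bar\rho$ by $\rho$. All the other factors are closed, so we may then replace $\rho$ by a closed form on $X$ representing $\kappa$. Finally,
\[
\int_X(\sigma\wedge\bar\sigma)^m\cdot\int_{M'}\Theta'\wedge\overline{\Theta'}=\int_M\Theta\wedge\bT=1 .
\]
Comparing with \eqref{q} proves \eqref{dual}.

By Theorems \ref{curK} and \ref{curM}, $q_\sigma$ is nondegenerate. Since $\ell$ and $q_\sigma$ are real, \eqref{dual} shows that $\kappa$ is a real class. By Theorem \ref{deg}(2) and \eqref{pik},
\[
\ell(\kappa)=\pi(\sigma)=m .
\]
Taking $\alpha=\kappa$ in \eqref{dual} now gives
\[
q_\sigma(\kappa,\kappa)=1 .
\]

By Theorems \ref{curK} and \ref{curM}, there is a closed current $T$ on $X$ that dominates $\sigma$, with $[T]=\pm\kappa$. Its pull-back to $M$ still dominates $\sigma$, by Remark \ref{domrem}. Theorem \ref{deg}(4) gives
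\[
\pm m=\ell([T])\geq\re\pi(\sigma)=m .
\]
So the sign is positive and equality holds. Therefore $\sigma_k=\sigma$ is positive.
\end{proof}

\section{Proof of the Main Theorem}\label{final}

It is enough to find a parallel strictly positive $(2,0)$-form on $M$. We may do this on a finite \'etale cover, since summing such a form over the sheets gives one on $M$.

The $n$-th power of any hyperhermitian form trivializes the canonical bundle smoothly, so $c_1(M,I)=0$. By Theorem \ref{BB} we may assume that $(M,I)=X_0\times\dots\times X_r$. Let $\xi_1,\dots,\xi_d$ be a basis of the holomorphic $1$-forms on the torus $X_0$, and let $\sigma_1,\dots,\sigma_r$ be given by Theorem \ref{eq}. Put
\[
\Omega_*=\sum_{a=1}^dP(i\xi_a\wedge\bar\xi_a)+\sum_{k=1}^r\sigma_k .
\]
The forms $\xi_a$ are parallel by Lemma \ref{oneforms}. Each $\sigma_k$ is holomorphic and satisfies $J\bar\sigma_k=\sigma_k$, so it is parallel by Lemma \ref{comm}. Hence $\nabla\Omega_*=0$.

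Every summand of $\Omega_*$ is positive. Suppose that $\Omega_*(v,jv)=0$. By \eqref{PR}, $\xi_a(v)=0$ for all $a$, so $v$ has no component along $X_0$. For $k\geq1$, the Hermitian form $h_{\sigma_k}$ is semipositive and $h_{\sigma_k}(v,v)=0$. Hence $\sigma_k(v,\cdot)=0$, and $v$ has no component along $X_k$ either. So $v=0$. Thus $\Omega_*$ is strictly positive, and it defines a hyperK\"ahler metric for $(I,J,K)$. This proves Theorem \ref{main}. \qed

\begin{remark}
\upshape
We have not proved Theorem \ref{main} for all Fujiki manifolds. The K\"ahler or Moishezon hypothesis enters only through Theorems \ref{BB}, \ref{curK} and \ref{curM}, none of which involves a hypercomplex structure.
\end{remark}

\end{document}
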